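\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\rb}{\bar\rho}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}

\title{Galois representations with no lift to characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be a prime. Every mod $p$ representation of the absolute Galois group of a finite or global field is known to lift to characteristic zero, provided that ramified coefficient rings are allowed. We show that this fails, already in dimension three, for every other finitely generated field of characteristic different from $p$. For $p\geq 5$ and any $m\geq 1$, we give a three-dimensional representation over $\QQ(t)$ that lifts to a coefficient ring exactly when $p^m$ vanishes in that ring. Finally, for function fields of dimension at least three over any infinite field of characteristic different from $p$, including $\CC(x,y,z)$, we construct three-dimensional representations that lift to no coefficient ring in which $p$ is nonzero.
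\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
Let $K$ be a field with absolute Galois group $G_K$, let $k$ be a finite field of characteristic $p$, and let $\rb:G_K\to\GL_n(k)$ be a continuous representation. By a \emph{coefficient ring} we mean a complete noetherian local ring $A$ with finite residue field $k_A$, together with an embedding $k\hookrightarrow k_A$. A \emph{lift} of $\rb$ to $A$ is a continuous homomorphism $G_K\to\GL_n(A)$ whose reduction is $\rb\otimes_k k_A$. We say that $\rb$ \emph{lifts to characteristic zero} if it lifts to the ring of integers $\OO_E$ of some finite extension $E$ of $\QQ_p$. This paper is about the following question.
\begin{quote}
\emph{For which fields $K$ does every $\rb$ lift to characteristic zero?}
\end{quote}

The classical fields of number theory all have this property. For local fields it follows from the work of Clozel--Harris--Taylor \cite{CHT} when the residue characteristic is not $p$, and from that of Emerton--Gee \cite{EG} for $p$-adic fields. For global fields, a long series of lifting theorems, from Ramakrishna \cite{Ram} to Fakhruddin--Khare--Patrikis \cite{FKP}, has recently been completed by Luo \cite{Luo}, who needs no hypothesis on $\rb$.

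For arbitrary fields, attention has centered on lifts to the ring $W_2(k)$ of Witt vectors of length two. Khare and Serre showed that these exist when $n=2$ \cite{Kha}, and asked about larger $n$; see \cite[Question 1.1]{KL}. Merkurjev and Scavia gave a negative answer \cite{MS1,MS2}. This does not decide the question above. Indeed, if $E/\QQ_p$ is ramified with uniformizer $\varpi$, then $\OO_E/\varpi^2$ is a $k$-algebra, so every $\rb$ lifts to it. The later obstructions depend nonlinearly on the earlier choices, and $E$ itself may vary. The two problems do have different answers: Scavia \cite{Sca} has found representations of $G_\QQ$ with no lift to $\ZZ/p^2$, and by Luo's theorem these lift to characteristic zero.

To our knowledge, no representation of an absolute Galois group was known to have no lift to characteristic zero. We show that such representations exist in dimension three, and we answer the question above for all finitely generated fields.

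\subsection{Finitely generated fields}
The following result combines Theorem \ref{thm:fg} and Corollary \ref{cor:irred}.

\begin{thm}\label{main:fg}
Let $K$ be a finitely generated field of characteristic different from $p$ that is neither finite nor global. Let $n\geq 3$ and $k\neq\FF_p$.
\begin{enumerate}
\item There is a representation $G_K\to\GL_n(k)$, whose image is an abelian $p$-group, that does not lift to characteristic zero.
\item For some finite separable extension $L/K$, there is a surjection $G_L\to\GL_n(k)$ that does not lift to characteristic zero.
\item There is an absolutely irreducible representation of $G_K$, of some dimension and over some finite field of characteristic $p$, that does not lift to characteristic zero.
\end{enumerate}
\end{thm}

Together with Luo's theorem, this gives a classification.

\begin{cor}\label{main:cor}
Let $K$ be a finitely generated field. Every mod $p$ representation of $G_K$ lifts to characteristic zero if and only if $K$ is finite, global, or of characteristic $p$.
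\end{cor}

\subsection{The field $\QQ(t)$}
Over $\QQ(t)$ we can take $k=\FF_p$, and we can say exactly which rings admit a lift. The next statement is extracted from Theorem \ref{thm:Qt} and Corollary \ref{cor:irred}.

\begin{thm}\label{main:Qt}
Let $p\geq 5$.
\begin{enumerate}
\item For each $m\geq 1$, there is a representation $G_{\QQ(t)}\to\GL_3(\FF_p)$ that lifts to a coefficient ring $A$ if and only if $p^mA=0$.
\item There is an absolutely irreducible representation of $G_{\QQ(t)}$ over $\FF_p$ that lifts to $A$ only if $pA=0$.
\end{enumerate}
\end{thm}

\subsection{Function fields over an arbitrary base}
Both theorems above use the action of a decomposition group on tame inertia through the cyclotomic character. This action is trivial when $K$ contains all roots of unity. In that case we find a second obstruction, which comes from the topology of the space of valuations of $K$. It gives the following result, proved in Section \ref{sec:geom}.

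\begin{thm}\label{main:geom}
Let $F$ be an infinite field of characteristic different from $p$, and let $K/F$ be a finitely generated extension of transcendence degree at least $3$. Assume that $|k|\geq p^3$. Then there is a unitriangular representation $G_K\to\GL_3(k)$ whose restriction to $G_{K\overline F}$ lifts to a coefficient ring $A$ only if $pA=0$.
\end{thm}

Two cases escape our methods. We do not know whether two-dimensional representations of absolute Galois groups always lift to characteristic zero. Nor do we know whether all representations lift when $K$ is the function field of a surface over an algebraically closed field.

\subsection{Relation to recent work}
The closest results concern $W_2(k)$. Merkurjev and Scavia \cite{MS2} determine all pairs $(n,k)$ for which every Galois representation lifts to $W_2(k)$, by computing negligible cohomology classes. De Clercq \cite{DC} obtains counterexamples over iterated Laurent series fields from commuting matrices, and points out that his reduction to graded modules is not available over ramified rings.

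Before these papers, Florence \cite{Flo} gave a triangular three-dimensional representation over $\QQ((t))$ with no \emph{triangular} lift to $\ZZ/p^2$. He used a class in $H^1(\QQ,\FF_p(2))$ that does not lift modulo $p^2$. The representation in Theorem \ref{main:Qt}~(1) rests on the same idea. The new point is that, for $p\geq 5$, every lift to every coefficient ring has a prescribed triangular form over $\QQ((t))$.

If one fixes the ramification, replacing $G_K$ by the fundamental group of a given variety, then non-liftable representations are known. Varieties with finite fundamental group provide examples, and Landesman and Litt \cite[\S9.2]{LL} give examples on generic curves. In our theorems the lift may ramify anywhere, even along infinitely many divisors.

Several ingredients of the proofs are borrowed. Groups of commuting regular unipotent matrices were used by Serre \cite{Ser} to obstruct lifts of representations of finite groups; see also \cite[\S2]{KL}. The eigenvalue argument in Proposition \ref{prop:matrix} is the one from Grothendieck's monodromy theorem. The embedding of a dual complex into a space of valuations is due to Berkovich and Thuillier \cite{Thu}. Coverings of dual graphs were used to study local-global principles for torsors by Harbater, Hartmann and Krashen \cite{HHK}. Luo's theorem is used only for the ``if'' part of Corollary \ref{main:cor}.

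\subsection{Notation}
We write $\varepsilon$ for the $p$-adic cyclotomic character. If $K$ contains a chosen primitive $e$-th root of unity and $f\in K^\times$, we write $\chi_f:G_K\to\ZZ/e$ for the Kummer character of $f$. The letter $N$ denotes the upper triangular nilpotent Jordan block of the relevant size. For a coefficient ring $A$, the kernel of $\GL_n(A)\to\GL_n(k_A)$ is a pro-$p$ group. To prove that $p^mA=0$, it is enough to treat the finite quotients of $A$.

We use the following description of tame inertia \cite[\S\S5.2--5.3]{EP}. Let $v$ be a valuation of $K$, of any rank, with value group $\Lambda$ and residue characteristic different from $p$. Let $I\subset D\subset G_K$ be inertia and decomposition groups of $v$. Then $D$ surjects onto the absolute Galois group of the residue field. Moreover, if $I(p)$ is the maximal pro-$p$ quotient of $I$, there is a $D$-equivariant isomorphism
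\begin{equation}\label{eq:tame}
I(p)\xrightarrow{\ \sim\ }\Hom(\Lambda,\ZZ_p(1)),\qquad
s\longmapsto\Bigl(v(f)\mapsto \bigl(s(f^{1/p^j})/f^{1/p^j}\bigr)_{j\geq1}\Bigr).
\end{equation}
In particular, $I(p)$ is abelian and $D$ acts on it through $\varepsilon$.

\section{The obstruction from tame inertia}

Throughout this section, $n\geq 3$. We begin with the equations satisfied by two tame inertia elements and an element of the decomposition group.

\subsection{A system of matrix equations}

\begin{prop}\label{prop:matrix}
Let $q\geq 2$ be an integer, and let $S,T,\Phi\in\GL_n(\OO_E)$ satisfy
\[
ST=TS,\qquad \Phi S\Phi^{-1}=S^q,\qquad \Phi T\Phi^{-1}=T^q .
\]
Suppose that $S$ reduces to $1+N$ and that $T$ reduces to $1+aN$, for some $a$ in the residue field of $E$. Then $a\in\FF_p$.
\end{prop}

\begin{proof}
Enlarge $E$ so that it contains the eigenvalues of $S$ and $T$. The set of eigenvalues of each of these matrices is stable under $q$-th powers, so it consists of roots of unity. They all reduce to $1$, hence have $p$-power order. By Lemma \ref{lem:cyclic}, we have $T=g(S)$ for a polynomial $g\in\OO_E[x]$ of degree less than $n$, and $g$ reduces to $1+a(x-1)$.

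Suppose first that $S$ has two distinct eigenvalues $\zeta$ and $\zeta'$. The polynomial $(g(x)-g(y))/(x-y)\in\OO_E[x,y]$ reduces to the constant $a$. Therefore
\[
\delta=\frac{g(\zeta)-g(\zeta')}{\zeta-\zeta'}
\]
lies in $\OO_E$ and reduces to $a$. Now $g(\zeta)$ and $g(\zeta')$ are eigenvalues of $T$, so $\delta\in\QQ_p(\mu_{p^\infty})$. This field has residue field $\FF_p$, whence $a\in\FF_p$.

Suppose next that $S$ has a single eigenvalue. Then so does $T=g(S)$. The unipotent parts of $S$ and $T$ are integral, have the same reductions as $S$ and $T$, and satisfy the same equations. So we may assume that $S$ and $T$ are unipotent. Put $X=\log S$. Then $1,X,\dots,X^{n-1}$ is a basis of $E[S]$, and we may write $\log T=\sum_{i=1}^{n-1}c_iX^i$. Conjugation by $\Phi$ multiplies both $X$ and $\log T$ by $q$. Thus $(q^i-q)c_i=0$, and $\log T=cX$ with $c=c_1$. It follows that
\[
T=\sum_{i=0}^{n-1}\binom ci(S-1)^i .
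\]
Comparing with $g$, and using $n\geq3$, we see that $c$ and $\binom c2$ are integral and reduce to $a$ and $0$. Hence $a(a-1)=0$.
\end{proof}

\subsection{Valuations of rank two}
Fix $a\in k\setminus\FF_p$ and a power $e$ of $p$ with $e\geq n$. The matrices $1+N$ and $1+aN$ commute and have order dividing $e$.

\begin{prop}\label{prop:local}
Let $\mathcal K$ be a field containing a primitive $e$-th root of unity. Let $w$ be a valuation of $\mathcal K$ whose value group is free abelian with basis $w(x),w(y)$, for some $x,y\in\mathcal K^\times$. Assume that its residue field $\kappa$ has characteristic different from $p$, and that $\kappa(\mu_{p^\infty})/\kappa$ is infinite. Then the representation
\[
\bar\sigma:G_{\mathcal K}\to\GL_n(k),\qquad \bar\sigma(g)=(1+N)^{\chi_x(g)}(1+aN)^{\chi_y(g)}
\]
does not lift to characteristic zero.
\end{prop}

\begin{proof}
Let $\sigma$ be a lift to $\OO_E$, and let $I\subset D$ be inertia and decomposition groups of $w$. The image of $\sigma$ is a pro-$p$ group, so $\sigma|_I$ factors through $I(p)$. By \eqref{eq:tame}, there are $s,t\in I$ on which $(\chi_x,\chi_y)$ takes the values $(1,0)$ and $(0,1)$.

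The closed subgroup $\varepsilon(D)$ of $\ZZ_p^\times$ is infinite, hence open. So there is $\phi\in D$ such that $q=\varepsilon(\phi)$ is an integer greater than $1$. By \eqref{eq:tame} again, the matrices $\sigma(s)$, $\sigma(t)$ and $\sigma(\phi)$ satisfy the hypotheses of Proposition \ref{prop:matrix}. This contradicts the choice of $a$.
\end{proof}

\begin{ex}
Let $p$ be odd and let $\ell\equiv1\pmod p$ be a prime. Taking $n=3$ and $e=p$, we obtain non-liftable representations with values in $\GL_3(\FF_{p^2})$ for the fields $\QQ_\ell((t))$ and $\FF_\ell((x))((y))$. Their image is $(\ZZ/p)^2$.
\end{ex}

\subsection{Passage to finitely generated fields}
The following is a more precise form of Theorem \ref{main:fg}~(1). The auxiliary integer $r$ will be used in Section \ref{sec:irred}.

\begin{thm}\label{thm:fg}
Let $K$, $n$ and $k$ be as in Theorem \ref{main:fg}, and let $r\geq1$ be an integer invertible in $K$. There exist
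\begin{itemize}
\item a discrete valuation $v$ of $K$, whose residue field has the same characteristic as $K$ and contains a primitive $r$-th root of unity, and
\item a representation $\rb:G_K\to\GL_n(k)$, whose image is an abelian $p$-group,
\end{itemize}
such that the restriction of $\rb$ to $G_{K_v}$ does not lift to characteristic zero.
\end{thm}

\begin{proof}
Since $K$ is neither finite nor global, it is a finite extension of a rational function field $K_0(t)$, with $K_0$ infinite and finitely generated. The minimal polynomial over $K_0$ of a primitive $er$-th root of unity defines a discrete valuation of $K_0(t)$. Let $v$ be an extension of it to $K$. Its residue field $\kappa_v$ is a finite extension of $K_0(\mu_{er})$, and $\mu_e\subset K_v$ by Hensel's lemma.

The field $\kappa_v$ is infinite and finitely generated. It therefore has a discrete valuation $v'$ whose residue field $\kappa$ is finitely generated and of characteristic different from $p$. Indeed, if $\kappa_v$ is a number field, take a prime not above $p$. Otherwise $\kappa_v$ is finite over some $K_1(t')$, and we extend the $t'$-adic valuation. A finite extension of $\kappa$ contains only finitely many roots of unity, so $\kappa(\mu_{p^\infty})/\kappa$ is infinite.

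The composite of $v$ and $v'$ is a valuation of $K_v$ with value group $\ZZ^2$ and residue field $\kappa$. Proposition \ref{prop:local} gives a non-liftable representation $(1+N)^{\chi_x}(1+aN)^{\chi_y}$ of $G_{K_v}$. By Lemma \ref{lem:approx}, the characters $\chi_x$ and $\chi_y$ extend to characters $G_K\to\ZZ/e$, and the same formula then defines $\rb$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main:cor}]
The ``only if'' part is Theorem \ref{thm:fg}. If $K$ is finite or has characteristic $p$, then $G_K$ has $p$-cohomological dimension at most $1$, so every $\rb$ lifts step by step to $W(k)$. If $K$ is global, \cite[Theorem 1.1]{Luo} states that every continuous $\rb:G_K\to\GL_n(k)$ has a lift to characteristic zero, unramified outside a finite set of primes.
\end{proof}

\section{Representations over $\QQ(t)$}

In this section, $p\geq5$ and $n=3$. We fix $m\geq1$ and, by Dirichlet's theorem, a prime $\ell$ such that $\ell-1$ has $p$-adic valuation exactly $m$.

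\subsection{The construction}
For a unit $u$, put $d(u)=\diag(u^2,u,1)$, so that $d(u)Nd(u)^{-1}=uN$. When $X^3=0$, we write $\exp X=1+X+X^2/2$.

Since $\FF_\ell$ contains a primitive $p^m$-th root of unity, Lemma \ref{lem:approx} provides a cocycle $c\in Z^1(G_\QQ,\ZZ/p^m(2))$ whose restriction to an inertia group at $\ell$ is surjective. We inflate it to $G_{\QQ(t)}$. Let $b\in Z^1(G_{\QQ(t)},\ZZ_p(1))$ be the Kummer cocycle attached to a compatible system of roots of $t$. After choosing a basis of $\ZZ_p(1)$, we define
\[
\rho_m(g)=\exp\bigl(b(g)N+c(g)N^2\bigr)\,d(\varepsilon(g))\in\GL_3(\ZZ/p^m).
\]
The cocycle relations say that $\rho_m$ is a homomorphism. Let $\rb:G_{\QQ(t)}\to\GL_3(\FF_p)$ be its reduction.

\subsection{The shape of a lift}

\begin{thm}\label{thm:Qt}
For a coefficient ring $A$, the following are equivalent:
\begin{enumerate}
\item $p^mA=0$;
\item $\rb$ lifts to $A$;
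\item the restriction of $\rb$ to $G_{\QQ((t))}$ lifts to $A$.
\end{enumerate}
\end{thm}

\begin{proof}
If (1) holds, then $\rho_m$ gives a lift to $A$, and clearly (2) implies (3). So let $\rho$ be a lift as in (3). We may assume that $A$ is finite.

Write $G_{\QQ((t))}=\widehat\ZZ(1)\rtimes G_\QQ$, where $G_\QQ$ is the subgroup fixing the chosen roots of $t$. Then $b$ vanishes on $G_\QQ$, and $c$ vanishes on $\widehat\ZZ(1)$. Choose $s\in\widehat\ZZ(1)$ with $b(s)=1$, and put $S=\rho(s)$. This matrix reduces to $\exp N$, has $p$-power order, and satisfies
\begin{equation}\label{eq:conj}
\rho(g)S\rho(g)^{-1}=S^{\varepsilon(g)}\qquad(g\in G_\QQ).
\end{equation}
By Lemma \ref{lem:cyclic}, the algebra $R=A[S]$ is free of rank $3$ and reduces to $k_A[N]$.

\emph{The matrix $S$ is conjugate to $\exp N$.} Choose $g_0\in G_\QQ$ such that $u=\varepsilon(g_0)$ is a primitive $(p-1)$-th root of unity in $\ZZ_p$. Conjugation by $\rho(g_0)$ is an automorphism $\iota$ of $R$ with $\iota(S)=S^u$, so $\iota^{p-1}=1$. Hence $R$ is the direct sum of the eigenspaces of $\iota$ for the powers of $u$, and the ranks of these eigenspaces can be read in $k_A[N]$.

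Since $p\geq5$, the elements $1,u,u^2,u^3$ are distinct modulo $p$. The eigenspaces for $1,u,u^2$ therefore have rank one, and the eigenspace for $u^3$ is zero. Let $X$ be a lift of $N$ in the $u$-eigenspace. Then $1,X,X^2$ is a basis of $R$, and $X^3=0$.

We may now write uniquely $S=\alpha\exp(\beta X+\gamma X^2)$, with $\alpha,\beta\in1+\mm_A$ and $\gamma\in A$. The equation $\iota(S)=S^u$ gives $\alpha^{u-1}=1$ and $(u^2-u)\gamma=0$. As $u-1\in\ZZ_p^\times$ and $1+\mm_A$ is a $p$-group, we get $\alpha=1$ and $\gamma=0$. Replacing $X$ by $\beta X$, we have $S=\exp X$. If $e_3$ is the last standard basis vector, then $X^2e_3,Xe_3,e_3$ is a basis of $A^3$ that lifts the standard basis. Writing $\rho$ in this basis, we may assume that $S=\exp N$.

\emph{The cocycle $c$ lifts to $A$.} By \eqref{eq:conj}, we have $\rho(g)N\rho(g)^{-1}=\varepsilon(g)N$ for $g\in G_\QQ$. So $\rho(g)d(\varepsilon(g))^{-1}$ commutes with $N$, and there is a unique expression
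\[
\rho(g)=\psi(g)\exp\bigl(c_1(g)N+c_2(g)N^2\bigr)\,d(\varepsilon(g)),\qquad \psi(g)\in A^\times,\quad c_i(g)\in A.
\]
Because $\rho$ is a homomorphism, $c_2$ is a cocycle with values in $A(2)$. It has the same image as $c$ in $k_A(2)$.

\emph{Conclusion.} On inertia at $\ell$, the cocycle $c_2$ is a homomorphism that factors through tame inertia. By the choice of $c$, there is an inertia element $\tau$ such that $c_2(\tau)$ is a unit. If $\phi$ is an arithmetic Frobenius element at $\ell$, then
\[
\ell^2c_2(\tau)=c_2(\phi\tau\phi^{-1})=c_2(\tau^\ell)=\ell\,c_2(\tau).
\]
Thus $\ell-1=0$ in $A$, that is, $p^mA=0$.
\end{proof}

\section{Irreducible representations}\label{sec:irred}

The representations constructed so far are triangular. However, the obstruction to lifting them is visible at one discrete valuation, and this lets us transfer it to representations with large image.

\begin{prop}\label{prop:irred}
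Let $K$ be an infinite finitely generated field, let $v$ be a discrete valuation of $K$ of residue characteristic different from $p$, and let $\bar\sigma:G_{K_v}\to\GL_n(k)$ be a representation.
\begin{enumerate}
\item There are a finite separable extension $L/K$ with $G_{K_v}\subset G_L$ and a surjection $\rb_L:G_L\to\GL_n(k)$ extending $\bar\sigma$.
\item Suppose that the image of inertia under $\bar\sigma$ is a $p$-group. Suppose also that, for some prime $r\neq p$, both $k$ and the residue field of $v$ contain a primitive $r$-th root of unity. Then there is an absolutely irreducible representation $\rb$ of $G_K$ over $k$ such that, if $\rb$ lifts to a coefficient ring $A$, so does $\bar\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Embed $\GL_n(k)$ in a symmetric group $\mathfrak S_h$. Then $\bar\sigma$ defines an \'etale algebra $K_v[x]/(P_0)$ of degree $h$. By Krasner's lemma, every monic polynomial of degree $h$ close enough to $P_0$ defines the same algebra. The field $K$ is Hilbertian, and Hilbert subsets of $K^h$ are dense in $K_v^h$ \cite[\S3]{Gey}. So we may choose such a polynomial in $K[x]$ with Galois group $\mathfrak S_h$. After numbering its roots suitably, we obtain a surjection $\pi:G_K\to\mathfrak S_h$ that extends $\bar\sigma$. Define $L$ by $G_L=\pi^{-1}(\GL_n(k))$, and put $\rb_L=\pi|_{G_L}$.

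(2) The places of $L$ above $v$ correspond to the double cosets $G_{K_v}gG_L$. Let $w$ be the place attached to the double coset of $1$, which is $G_L$ itself. By Lemma \ref{lem:approx}, there is a character $\psi:G_L\to k^\times$ of order $r$ that is ramified at $w$ and unramified at the other places above $v$. Let $W$ be the space of $\rb_L\otimes\psi$, and let $\rb$ be the representation of $G_K$ on
\[
V=\Ind_{G_L}^{G_K}W=\bigoplus_{g\in G_K/G_L}gW .
\]

Let $I\subset G_{K_v}$ be the inertia group, and let $Q$ be the kernel of $I\to I(p)$. This is a normal subgroup of $G_{K_v}$ of pro-order prime to $p$. By hypothesis $\pi(Q)=1$. So $Q$ acts on $gW$ by the scalar character $y\mapsto\psi(g^{-1}yg)$. By the choice of $\psi$, this character is nontrivial for $g\in G_L$ and trivial otherwise. Thus $W$ is the $\psi$-isotypic component of $V|_Q$.

In particular, the projection onto $W$ lies in the image of the group algebra of $G_K$. Its conjugates are the projections onto the spaces $gW$. A nonzero subrepresentation of $V\otimes\overline k$ must therefore meet $W\otimes\overline k$. Since $W$ is absolutely irreducible and generates $V$, it follows that $V$ is absolutely irreducible.

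Finally, let $\rho$ be a lift of $\rb$ to $A$, and let $[\psi]$ be the Teichm\"uller lift of $\psi$. The group $\rho(Q)$ is finite of order prime to $p$. So the $[\psi]$-isotypic component of $\rho|_Q$ is a free direct summand lifting $W$, and it is stable under $G_{K_v}$. Its twist by $[\psi]^{-1}$ is a lift of $\bar\sigma$.
\end{proof}

\begin{cor}\label{cor:irred}
Parts (2) and (3) of Theorem \ref{main:fg} hold, as does part (2) of Theorem \ref{main:Qt}.
\end{cor}

\begin{proof}
For Theorem \ref{main:fg}~(2), apply Proposition \ref{prop:irred}~(1) to the local representation of Theorem \ref{thm:fg}. For Theorem \ref{main:fg}~(3), choose a prime $r$ that is invertible in $K$ and does not divide $p(p-1)$. Then $k=\FF_p(\mu_r)$ is different from $\FF_p$, and Theorem \ref{thm:fg} supplies the hypotheses of Proposition \ref{prop:irred}~(2). For Theorem \ref{main:Qt}~(2), use Theorem \ref{thm:Qt} with $m=1$, the $t$-adic valuation, and $r=2$.
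\end{proof}

\begin{rem}
For $k=\FF_p(\mu_r)$ as above, we may regard $V$ as a representation over $\FF_p$. Then $V\otimes_{\FF_p}k$ is the sum of the Frobenius twists of $V$. The corresponding twists of $\psi|_Q$ are pairwise distinct, so the $\psi$-isotypic component is still $W$. The same proof shows that this representation does not lift to characteristic zero. Hence every field as in Theorem \ref{main:fg} has a non-liftable representation over $\FF_p$.
\end{rem}

\section{The obstruction from families of valuations}\label{sec:geom}

In this section $n=3$ and $|k|\geq p^3$.

\subsection{Overview}
Put $\overline R=k[x]/(x^3)$, and identify $\GL_3(k)$ with the group of $k$-linear automorphisms of $\overline R$ by means of the basis $x^2,x,1$. The group $U=1+x\overline R$ acts on $\overline R$ by multiplication. The additive group of $k$, which we denote by $\Pi$, acts by the algebra automorphisms $z\cdot x=x+zx^2$. The resulting subgroup
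\[
H=U\rtimes\Pi\subset\GL_3(k)
\]
is the full unitriangular group. Let $\lambda:U\to k$ be the coefficient of $x$. It is a $\Pi$-invariant homomorphism. If $\lambda(u)\neq0$, then $u$ generates the $k$-algebra $\overline R$, and so has a cyclic vector.

Suppose that $\rb$ takes values in $H$, and that the image of inertia at some valuation contains such a $u$. Then any lift of $\rb$ determines a lift of the algebra $\overline R$, namely the centralizer of inertia. As the valuation moves, these algebras form a local system. We will construct a family of valuations along which the monodromy of $\overline R$ is the action of $\Pi$, and whose fundamental group is \emph{exactly} $\Pi$. A lift of $\rb$ then lifts this action of the finite group $\Pi$, and a lemma of Serre forces $p=0$.

\subsection{Simply connected families}
A \emph{real valuation} of a field $L$ is a valuation $L^\times\to\RR$; we do not identify proportional valuations. We give the set of real valuations the topology of pointwise convergence, which is Hausdorff.

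\begin{prop}\label{prop:monodromy}
Let $K$ be a field containing an algebraically closed field $\overline F$ of characteristic different from $p$. Let $\rb:G_K\to H$ be a representation whose composition with $H\to\Pi$ is surjective, and let $L/K$ be the corresponding $\Pi$-extension. Suppose that there is a $\Pi$-stable set $\Sigma$ of real valuations of $L$, trivial on $\overline F$, such that
\begin{enumerate}
\item $\Sigma$ is homeomorphic to a connected and simply connected finite simplicial complex, and
\item the homomorphism $\lambda\circ\rb:G_L\to k$ is nontrivial on the inertia groups of every $v\in\Sigma$.
\end{enumerate}
If $\rb$ lifts to a coefficient ring $A$, then $pA=0$.
\end{prop}

\begin{proof}
We may assume that $A$ is finite. Let $M/K$ be the finite Galois extension cut out by a lift. Regard $\Gamma=\Gal(M/K)$ as a subgroup of $\GL_3(A)$, and put $\Delta=\Gal(M/L)$. Both are $p$-groups.

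\emph{Valuations of $M$.} Let $\widetilde\Sigma$ be the space of real valuations of $M$ whose restriction to $L$ lies in $\Sigma$. The group $\Gamma$ acts on it by homeomorphisms. For $f\in M^\times$, the nonzero coefficients of the minimal polynomial of $f$ over $L$ have bounded valuations on the compact space $\Sigma$. By the Newton polygon, $w(f)$ is then bounded for $w\in\widetilde\Sigma$. So $\widetilde\Sigma$ is a closed subset of a product of compact intervals, and is compact. Each $v\in\Sigma$ extends to $M$, and its extensions form one $\Delta$-orbit. Hence $\widetilde\Sigma/\Delta\to\Sigma$ is a continuous bijection, and therefore a homeomorphism.

\emph{A locally constant family of algebras.} For $w\in\widetilde\Sigma$, let $\Delta_w$ be its stabilizer in $\Delta$, and let $R_w\subset M_3(A)$ be the $A$-algebra generated by $\Delta_w$. Note that $R_{gw}=gR_wg^{-1}$ for all $g\in\Gamma$.

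The inertia subgroup of $\Delta_w$ is a $p$-group. Since $\varepsilon$ is trivial on $G_K$, this subgroup is central in $\Delta_w$ by \eqref{eq:tame}. By hypothesis (2), it contains an element $s$ whose reduction $\bar s\in U$ satisfies $\lambda(\bar s)\neq0$. Lemma \ref{lem:cyclic} then gives $\Delta_w\subset A[s]$. Thus $R_w=A[s]$ is commutative, free of rank $3$, and reduces to the subalgebra $\overline R\otimes k_A$ of $M_3(k_A)$.

As $\Delta$ is finite and $\widetilde\Sigma$ is Hausdorff, we have $\Delta_{w'}\subset\Delta_w$ for all $w'$ near $w$. For such $w'$ we get $R_{w'}\subset R_w$, and these two algebras have the same cardinality. So the function $w\mapsto R_w$ is locally constant.

\emph{A covering of $\Sigma$.} Fix one value $R$ of this function. Let $\Sigma_R\subset\widetilde\Sigma$ be the open and closed subset where $R_w=R$. Let $\Gamma_R$ and $\Delta_R$ be the normalizers of $R$ in $\Gamma$ and $\Delta$.

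The image of $\Sigma_R$ in $\Sigma=\widetilde\Sigma/\Delta$ is open, closed and nonempty, so it is all of $\Sigma$. An element of $\Gamma$ that carries some point of $\Sigma_R$ into $\Sigma_R$ belongs to $\Gamma_R$. Consequently $\Sigma_R/\Delta_R=\Sigma$. Moreover, given $g\in\Gamma$ and $w\in\Sigma_R$, there is $\delta\in\Delta$ with $\delta gw\in\Sigma_R$. This shows that $\Gamma=\Delta\Gamma_R$, that is, $\Gamma_R/\Delta_R=\Pi$.

Let $Z$ be the centralizer of $R$ in $\Delta$. It is normal in $\Gamma_R$. For $w\in\Sigma_R$, the group $\Delta_w$ lies in the commutative algebra $R$, hence in $Z$. So the finite group $\Delta_R/Z$ acts freely on the compact Hausdorff space $\Sigma_R/Z$, with quotient $\Sigma$. In other words, $\Sigma_R/Z\to\Sigma$ is a principal covering with group $\Delta_R/Z$.

\emph{Conclusion.} By hypothesis (1), this covering is trivial. So $\Delta_R/Z$ permutes the connected components of $\Sigma_R/Z$ simply transitively. The stabilizer of a component in $\Gamma_R/Z$ therefore maps isomorphically onto $\Gamma_R/\Delta_R=\Pi$. Since $\Gamma_R/Z$ acts on $R$ by conjugation, we obtain an action of $\Pi$ on the $A$-algebra $R$. It reduces to the given action on $\overline R\otimes k_A$, because $U$ centralizes $\overline R$.

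The quotient $R/A$ is free of rank two. In the basis $x^2,x$ of $\overline R/k$, an element $z\in\Pi$ acts by $\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$. We have thus lifted this representation of $\Pi$ to $A$, and Lemma \ref{lem:serre} gives $pA=0$.
\end{proof}

\subsection{A configuration of divisors}
Let $K/F$ be as in Theorem \ref{main:geom}, of transcendence degree $d\geq3$. Purely inseparable extensions do not change $G_K$, so we may assume that $F$ is perfect. Replacing $F$ by its algebraic closure in $K$, we may also assume that $K/F$ is regular.

We first choose a homomorphism $\theta:G_K\to\Pi$ that is surjective on $G_{K\overline F}$. Write $K$ as a finite extension of $K_0(t)$, with $F\subset K_0$. The points $t=c+\zeta_p$, for $c\in F$, give infinitely many discrete valuations of $K$ that are trivial on $F$ and whose residue fields contain $\mu_p$. By Lemma \ref{lem:approx}, we can choose $\theta$ so that the images of inertia at finitely many of them generate $\Pi$. These inertia groups lie in $G_{K\overline F}$, as required.

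Let $L/K$ be the $\Pi$-extension cut out by $\theta$. It is the function field of a smooth, affine, geometrically integral $F$-variety $Y$ of dimension $d$, on which $\Pi$ acts freely. Put
\[
F'=F(\mu_{p^2}),\qquad J=\Gal(F'/F),\qquad L'=LF',
\]
so that $\Gal(L'/K)=\Pi\times J$.

\begin{lemma}\label{lem:bertini}
There are nonzero functions $f_0,f_1,f_2\in\OO(Y_{F'})$ with the following properties, for every $(z_0,z_1,z_2)\in\Pi^3$.
\begin{enumerate}
\item For each nonempty $B\subset\{0,1,2\}$, the subscheme of $Y_{\overline F}$ defined by the $z_if_i$ with $i\in B$ is nonempty and smooth of codimension $|B|$. It is irreducible if $|B|\leq2$.
\item If $(z,j)\in\Pi\times J$ is different from $(z_i,1)$, then $zjf_i$ does not vanish identically on any component of $\{z_0f_0=z_1f_1=z_2f_2=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal L\subset\OO(Y)$ be a finite-dimensional $\Pi$-stable subspace that contains $1$ and generates $\OO(Y)$ as an algebra. Let $\mathcal P$ be the $\overline F$-vector space of families $(f_{i,j})$ in $\mathcal L\otimes\overline F$, indexed by $\{0,1,2\}\times J$. The families $(jf_i)$ with $f_i\in\mathcal L\otimes F'$ form an $F$-structure on $\mathcal P$. Since $F$ is infinite, they are Zariski dense. So it suffices to prove (1) and (2) for a general point of $\mathcal P$, with $f_{i,j}$ in place of $jf_i$. There are finitely many conditions, and we may treat them one at a time.

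The functions $z_if_{i,1}$ define three general hyperplane sections of $Y_{\overline F}$ in an affine embedding. As $d\geq3$, property (1) is Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou}.

For (2), fix $y\in Y(\overline F)$. The vanishing at $y$ of $z_0f_{0,1}$, $z_1f_{1,1}$, $z_2f_{2,1}$ and $zf_{i,j}$ imposes four independent linear conditions on $\mathcal P$. This is clear if $j\neq1$. If $j=1$, it holds because $\Pi$ acts freely, and because $\mathcal L$ contains $1$ and separates points. The incidence variety in $Y_{\overline F}\times\mathcal P$ thus has dimension $d+\dim\mathcal P-4$. Its general fiber over $\mathcal P$ is empty or has dimension at most $d-4$, which proves (2).
\end{proof}

Fix such functions. For each $\tau=(z_0,z_1,z_2)\in\Pi^3$, choose a generic point $\eta_\tau$ of $\{z_0f_0=z_1f_1=z_2f_2=0\}$. Since $\Pi$ acts freely on $\Pi^3$, we can make these choices $\Pi$-equivariantly. The functions $y_i=z_if_i$ are a regular system of parameters at $\eta_\tau$, so the completed local ring there is a power series ring in $y_0,y_1,y_2$ over a field.

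For $t=(t_0,t_1,t_2)$ with $t_i\geq0$ and $\sum t_i=1$, the formula
\[
v_{\tau,t}\Bigl(\sum_\alpha c_\alpha y^\alpha\Bigr)=\min\{\,t_0\alpha_0+t_1\alpha_1+t_2\alpha_2 : c_\alpha\neq0\,\}
\]
defines a real valuation of $L\overline F$, trivial on $\overline F$. We recall the standard properties of these monomial valuations; see for example \cite{Thu}. The valuation $v_{\tau,t}$ does not depend on the choice of a coefficient field, and it is continuous in $t$. Its value group is $\ZZ t_0+\ZZ t_1+\ZZ t_2$. If $B=\{i:t_i>0\}$, it coincides with the monomial valuation of weights $(t_i)_{i\in B}$ on the localization at the prime ideal $(y_i)_{i\in B}$.

When $|B|\leq2$, the irreducibility in Lemma \ref{lem:bertini}~(1) shows that this last valuation depends only on the pairs $(z_i,t_i)$ with $i\in B$. So the triangles $t\mapsto v_{\tau,t}$ glue to a continuous $\Pi$-equivariant map from the join $\Pi*\Pi*\Pi$ of three copies of the finite set $\Pi$ to the space of real valuations of $L\overline F$. By Lemma \ref{lem:bertini}~(2), we have
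\begin{equation}\label{eq:values}
v_{\tau,t}(zjf_i)=\begin{cases}t_i&\text{if }(z,j)=(z_i,1),\\0&\text{otherwise.}\end{cases}
\end{equation}
This map is therefore injective, hence a homeomorphism onto its image $\Sigma$. A join of three nonempty finite sets is connected and simply connected, so $\Sigma$ satisfies hypothesis (1) of Proposition \ref{prop:monodromy}.

\subsection{The representation}

\begin{proof}[Proof of Theorem \ref{main:geom}]
Choose $a_0,a_1,a_2\in k$ linearly independent over $\FF_p$. Make $U$ a $G_K$-module through $\theta$. It is killed by $p^2$, so the Kummer characters $\chi_{f_i}:G_{L'}\to\ZZ/p^2$ define a class
\[
\prod_{i=0}^2(1+a_ix)^{\chi_{f_i}}\in\Hom(G_{L'},U)=H^1(L',U).
\]
Let $c\in Z^1(G_K,U)$ represent its corestriction to $K$. Then $\rb(g)=c(g)\theta(g)$ defines a representation $G_K\to H$.

Corestriction followed by restriction is the norm for $\Gal(L'/K)$, and $\lambda$ is $\Pi$-invariant. On $G_{L'}$ we therefore have
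\[
\lambda\circ\rb=\sum_{i=0}^2a_i\sum_{(z,j)\in\Pi\times J}\bar\varepsilon(j)^{-1}\chi_{zjf_i},
\]
where $\bar\varepsilon$ and the Kummer characters are taken modulo $p$. By \eqref{eq:tame} and \eqref{eq:values}, the restriction of this homomorphism to an inertia group of $v_{\tau,t}$ is $\sum_i a_i\chi_{z_if_i}$.

The value group of $v_{\tau,t}$ is a nonzero free abelian group generated by the $t_i$. So some $t_i$ is not divisible by $p$ in it, and by \eqref{eq:tame} the character $\chi_{z_if_i}$ modulo $p$ is nontrivial on inertia. Since the $a_i$ are linearly independent over $\FF_p$, the sum $\sum_i a_i\chi_{z_if_i}$ is nontrivial on inertia as well. Thus hypothesis (2) of Proposition \ref{prop:monodromy} holds for the restriction of $\rb$ to $G_{K\overline F}$, and that proposition finishes the proof.
\end{proof}

\appendix
\section{Cyclic matrices and approximation}

We collect here three known lemmas, with their short proofs.

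\begin{lemma}\label{lem:cyclic}
Let $A$ be a local ring, and let $S\in M_n(A)$ be a matrix whose reduction has a cyclic vector. Then the centralizer of $S$ in $M_n(A)$ is $A[S]$, which is free with basis $1,S,\dots,S^{n-1}$.
\end{lemma}

\begin{proof}
Let $\xi\in A^n$ lift a cyclic vector. By Nakayama's lemma, $\xi,S\xi,\dots,S^{n-1}\xi$ is a basis of $A^n$. A matrix commuting with $S$ is determined by its value on $\xi$, and that value is $g(S)\xi$ for a unique polynomial $g$ of degree less than $n$.
\end{proof}

The next lemma is a special case of a result of Serre, stated in \cite[\S2]{KL}.

\begin{lemma}\label{lem:serre}
Assume that $|k|>p$. If the representation $z\mapsto\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$ of the additive group of $k$ lifts to a coefficient ring $A$, then $pA=0$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a lift, and let $P$ be the characteristic polynomial of $S=\sigma(1)$. The ring $A[x]/(P)$ is local and contains $A$, so we may assume that $P$ has a root $\beta$ in $A$. The basis $(S-\beta)e_2,e_2$ lifts the standard basis, and $S$ is upper triangular in it. By Lemma \ref{lem:cyclic}, so is every $\sigma(z)$. After twisting by a character with trivial reduction, we may write
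\[
\sigma(z)=\begin{pmatrix}\chi(z)&c(z)\\0&1\end{pmatrix},\qquad c(z)\equiv z\pmod{\mm_A}.
\]
Since $\sigma(z)$ commutes with $\sigma(1)$, we have $\chi(z)=1+\gamma c(z)$, where $\gamma=(\chi(1)-1)/c(1)$. The relation $\sigma(z)^p=1$ now says that $c(z)$ is a root of
\[
x\sum_{i=0}^{p-1}(1+\gamma x)^i\in A[x].
\]
This polynomial has degree at most $p$, and it has more than $p$ roots that are pairwise distinct modulo $\mm_A$. So it is zero. Its linear coefficient is $p$.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $v_1,\dots,v_h$ be inequivalent discrete valuations of a field $K$, whose residue fields contain a primitive $e$-th root of unity. Let $M=\ZZ/e(j)$ for some $j\in\ZZ$. Then the restriction map
\[
H^1(K,M)\longrightarrow\prod_{i=1}^hH^1(K_{v_i},M)
\]
is surjective.
\end{lemma}

\begin{proof}
Put $K'=K(\mu_e)$. By Hensel's lemma, each $v_i$ splits completely in $K'$, and the $e$-th powers are open in $K_{v_i}^\times$. Over $K'$ we have $M\simeq\mu_e$. So Kummer theory and weak approximation show that $H^1(K',M)$ surjects onto $\prod_i\prod_{w\mid v_i}H^1(K'_w,M)$. The restriction to $K_{v_i}$ of a corestriction from $K'$ is the sum of its components at the places $w\mid v_i$, under the identifications $K'_w=K_{v_i}$. The lemma follows.
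\end{proof}

\end{document}
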